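\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\WW}{\mathscr{W}}

\begin{document}

\title[Return to equilibrium in a thermal wave field]{On the return to equilibrium of a classical particle coupled to a thermal wave field}
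\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82C05, 37A25; Secondary 60G15, 35L05.}
\keywords{Return to equilibrium, Kolmogorov flow, heat bath, radiation damping, Gaussian moving average, Titchmarsh's convolution theorem.}

\begin{abstract}
We ask whether a classical particle, coupled to a scalar wave field in three dimensions, returns to thermal equilibrium under the Hamiltonian dynamics. We prove that the dynamics is a Kolmogorov flow, and hence mixing, with respect to the Gibbs measure. The result holds at every temperature, for every non-zero smooth charge density with compact support, and for every smooth potential with finite partition function. It involves no dipole approximation, no smallness assumption, and no condition on the Fourier transform of the charge density. The proof treats the thermal force as a Gaussian moving average and steers it by means of Titchmarsh's convolution theorem.
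\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Hamiltonian system
\begin{equation}\label{eq:model}
\ddot\varphi=\Delta\varphi-\rho(\cdot-q),\qquad
\dot q=\frac{p}{\sqrt{1+|p|^2}},\qquad
\dot p=-\nabla V(q)-\int_{\R^3}\nabla\varphi(x)\rho(x-q)\,\ud x .
\end{equation}
It describes a particle with position $q$ and momentum $p$, which moves in an external potential $V$ and interacts with a real field $\varphi$ on $\R^3$ through a rigid charge density $\rho$.

The system \eqref{eq:model} is a standard model of radiation damping. Komech, Spohn, and Kunze \cite{KSK} proved that its finite energy solutions relax to the set of stationary states, when $V$ is confining and $\rho$ is radial and satisfies the \emph{Wiener condition} that $\hat\rho$ has no real zeros; see \cite{KK-survey} for later developments. At positive temperature the field has infinite energy, and the particle never comes to rest. The stationary states are then replaced by the Gibbs measure $\mu$.

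Our question is the following. Suppose that the initial state is drawn from a law that is absolutely continuous with respect to $\mu$. Do the expectations of all bounded observables converge to their equilibrium values? This property is called \emph{return to equilibrium}, and it is equivalent to mixing.

The closest earlier results are those of Jak\v{s}i\'c and Pillet \cite{JP1,JP2}. They proved mixing for nonlinear Hamiltonian systems that are coupled to a Gaussian reservoir through finitely many modes, under non-degeneracy assumptions on the spectral density of the coupling. For a particle in a wave field, this restriction amounts to the \emph{dipole approximation}, where the force of the field is evaluated at the origin instead of at $q$. The work of Eckmann, Pillet, and Rey-Bellet \cite{EPR} on anharmonic chains has the same restriction, with rational spectral densities. Linear models are treated in \cite{FKM,Dudnikova}. In \eqref{eq:model} the particle meets infinitely many modes, and both the noise and the friction depend on its trajectory. As far as we know, even the ergodicity of $\mu$ has remained open for this system.

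Our main result, Theorem \ref{thm:main}, states that \eqref{eq:model} defines a Kolmogorov flow for every $\rho\neq0$, every temperature, and every $V$ for which $\mu$ exists. In particular, the system returns to equilibrium. The Wiener condition is not needed, although the corresponding statement for the linearized system is false.

The central tool comes from the work of Pakkanen, Sottinen, and Yazigi \cite{PSY} on small ball properties of multivariate moving averages, which builds on Cherny \cite{Cherny}. By Titchmarsh's convolution theorem, a non-degenerate causal convolution has dense range. Shifts of the future noise can therefore steer a moving average close to any prescribed path, whatever its past. The thermal force in \eqref{eq:model} is a superposition of moving averages, one for each direction of propagation. We steer both the force and its gradient, and so place the particle in an artificial trap in which every small oscillation radiates. Near such a trajectory the past and the remote future can be varied independently, which forces tail events to be trivial.

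We borrow several other ideas. The translation representation of the field is due to Lax and Phillips \cite{LP}, and its use for heat baths goes back at least to \cite{JP2}. The choice of a trajectory with controllable linearization is in the spirit of Coron's return method \cite{Coron}. Lemma \ref{lem:rest} is a compactness--uniqueness argument as in \cite{BLR}, and the last step is a version of Hopf's argument \cite{Hopf}. Titchmarsh's theorem was applied, in a different way, to Hamiltonian fields of finite energy in \cite{KK}.

Section \ref{sec:main} sets up the dynamics and states the main result. Section \ref{sec:apps} derives convergence in total variation and discusses the Wiener condition. The main result is proved in Section \ref{sec:proofs}. Appendix \ref{app:tools} states the two external theorems that we use, and Appendix \ref{app:flow} constructs the flow.

\section{Preliminaries and main result}\label{sec:main}

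\subsection{Notation and conventions}

We fix an inverse temperature $\beta>0$ and real functions $\rho\in C_c^\infty(\R^3)$ and $V\in C^\infty(\R^3)$ such that
\begin{equation}\label{eq:standing}
\rho\not\equiv0,\qquad \int_{\R^3}e^{-\beta V(q)}\,\ud q<\infty .
\end{equation}
We choose $R>0$ so that $\rho(x)=0$ for $|x|\geqslant R$. The velocity is $v=v(p):=p/\sqrt{1+|p|^2}$.

Let $\Sigma:=\R\times\Sp$, with points $(\tau,\omega)$ and the product of the Lebesgue and surface measures, and let $\HH:=L^2(\Sigma)$. Let $\EE$ be the Hilbert space of distributions $y$ on $\Sigma$ such that $(1+\tau^2)^{-1/2}y\in H^{-2}(\Sigma)$. The embedding $\HH\subset\EE$ is Hilbert--Schmidt. The bracket $\langle\cdot,\cdot\rangle$ denotes both the inner product of $\HH$ and the pairing of distributions with test functions. It is applied componentwise to vectors and matrices. We write $(\theta_ty)(\tau,\omega):=y(\tau+t,\omega)$.

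For an interval $I$, let $\HH_I:=L^2(I\times\Sp)\subset\HH$, and let $\EE_I$ be its closure in $\EE$. We denote by $\gamma_I$ the law of white noise of intensity $1/\beta$ on $I\times\Sp$. This is a centred Gaussian measure with support $\EE_I$ and Cameron--Martin space $\HH_I$. If $\R$ is divided into finitely many intervals $I$, then $\gamma:=\gamma_\R$ is the image of the product of the $\gamma_I$ under addition.

For $f\in C_c^\infty(\R^3)$, the normalized Radon transform and its translates are
\begin{equation*}
f^\sharp(s,\omega):=\frac{1}{\sqrt{8}\,\pi}\int_{\{\omega\cdot x=s\}}f,\qquad
e_f(t)(\tau,\omega):=f^\sharp(t-\tau,\omega).
\end{equation*}
We set $r:=\rho^\sharp$. Primes and convolutions of functions on $\Sigma$ refer to the first variable.

\subsection{The thermal force as a moving average}

Define the $\HH^3$-valued function
\begin{equation*}
g(t,x)(\tau,\omega):=\omega\,r'(t-\omega\cdot x-\tau,\omega),\qquad (t,x)\in\R\times\R^3 .
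\end{equation*}
It is supported in the \emph{window}
\begin{equation*}
\WW(t,x):=\{(\tau,\omega):|\tau-t+\omega\cdot x|\leqslant R\}.
\end{equation*}
For $h\in\HH$ we have $\langle h,g(t,x)\rangle=-\nabla\psi_h(t,x)$, where
\begin{equation}\label{eq:MA}
\psi_h(t,x):=\int_{\Sp}(r*h)(t-\omega\cdot x,\omega)\,\ud\omega .
\end{equation}
When $h$ is replaced by white noise, this is a superposition of Gaussian moving averages with kernels $r(\cdot,\omega)$.

We take $X:=\R^6\times\EE$ as the phase space. For $(q_0,p_0,u)\in X$, consider
\begin{equation}\label{eq:system}
\dot q=v,\qquad \dot p=-\nabla V(q)+\langle y,g(t,q)\rangle,\qquad \dot y=-v\cdot g(t,q),
\end{equation}
with initial value $(q_0,p_0,u)$, and put $\Phi_t(q_0,p_0,u):=(q(t),p(t),\theta_ty(t))$. The field $\varphi$ and its momentum $\varpi$ are the distributions given by
\begin{equation}\label{eq:fields}
\langle\varphi(t)-\varphi_{q(t)},f\rangle:=\langle y(t),e_f(t)\rangle,\qquad
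\langle\varpi(t),f\rangle:=\langle y(t),\dot e_f(t)\rangle,
\end{equation}
where $\varphi_q:=\Delta^{-1}\rho(\cdot-q)$ is the Coulomb field. Up to a constant, the Hamiltonian of \eqref{eq:model} is
\begin{equation*}
\sqrt{1+|p|^2}+V(q)+\tfrac12\|\nabla(\varphi-\varphi_q)\|^2_{L^2}+\tfrac12\|\varpi\|_{L^2}^2 .
\end{equation*}
The following lemma, proved in Appendix \ref{app:flow}, identifies \eqref{eq:system} with \eqref{eq:model}. It also identifies the probability measure
\begin{equation*}
\mu:=Z^{-1}e^{-\beta(\sqrt{1+|p|^2}+V(q))}\,\ud q\,\ud p\otimes\gamma
\end{equation*}
with the Gibbs measure.

\begin{lemma}[The thermal dynamics]\label{lem:flow}\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item The system \eqref{eq:system} has a unique global solution for each initial value in $X$. The point $(q(t),p(t),y(t)-u)\in\R^6\times\HH$ depends smoothly on $t$ and on the initial value. The maps $\Phi_t$ form a flow that preserves $\mu$.
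\item The triple $(\varphi,q,p)$ solves \eqref{eq:model} in the sense of distributions, with $\dot\varphi=\varpi$. Under $\mu$, the fields $\varphi-\varphi_q$ and $\varpi$ are centred Gaussian, with covariances $\beta^{-1}(-\Delta)^{-1}$ and $\beta^{-1}$. They are independent of each other and of $(q,p)$.
\end{enumerate}
\end{lemma}

Since $|v|<1$, every trajectory has the property
\begin{equation}\label{eq:monotone}
t\mapsto t-\omega\cdot q(t)\ \text{ is strictly increasing for each }\omega\in\Sp .
\end{equation}
The window thus always advances, and a wave that has left it never comes back.

For later use, we record the friction kernel of a particle at rest and its Laplace transform:
\begin{equation}\label{eq:Gamma}
C_{ij}(s):=\langle g_i(s,0),g_j(0,0)\rangle,\qquad
\Gamma(\zeta):=\int_0^{2R}e^{-\zeta s}C(s)\,\ud s,\quad \zeta\in\mathbb{C}.
\end{equation}

\subsection{Return to equilibrium}

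\begin{definition}\label{def:filtrations}
The $\sigma$-algebras $\FF_t$ and $\GG_t$ on $X$ are generated by $q(t)$, $p(t)$, and the restriction of $y(t)$ to the open set
\begin{equation*}
\{\tau>t-\omega\cdot q(t)-R-1\}\qquad\text{and}\qquad\{\tau<t-\omega\cdot q(t)+R+1\},
\end{equation*}
respectively. Here the restriction is regarded as a distribution in the variables $(\tau-t+\omega\cdot q(t),\omega)$.
\end{definition}

Thus $\FF_t=\Phi_t^{-1}\FF_0$ records the particle, its near field, and the incoming waves. In $\GG_t=\Phi_t^{-1}\GG_0$, the incoming waves are replaced by the outgoing ones.

\begin{lemma}\label{lem:filtrations}
The family $(\FF_t)_{t\in\R}$ is decreasing and the family $(\GG_t)_{t\in\R}$ is increasing. Each of them generates the Borel $\sigma$-algebra of $X$, up to $\mu$-null sets.
\end{lemma}

\begin{proof}
Eliminating $y$ from \eqref{eq:system} gives a Volterra equation for $(q,p)$ on $[t,\infty)$. Its Picard iterates involve $y(t)$ only through the numbers $\langle y(t),g(t',x)\rangle$ with $|x-q(t)|\leqslant t'-t$. These test functions are supported in the region that defines $\FF_t$. Hence the trajectory after time $t$ is $\FF_t$-measurable, and so is $y(t')-y(t)$ for $t'\geqslant t$. The regions shrink by \eqref{eq:monotone}, so $\FF_{t'}\subset\FF_t$.

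If a test function $\chi$ is supported in $\{|\tau|\leqslant l\}$, then $\langle y(0),\chi\rangle$ agrees with an $\FF_{-t}$-measurable variable on the event $\{|q(-t)|<t-l\}$. By the invariance of $\mu$, the probability of this event tends to one as $t\to\infty$. This proves the claims about $\FF_t$. For $\GG_t$, solve the equation backwards in time.
\end{proof}

We can now state the main result. Its proof occupies Section \ref{sec:proofs}.

\begin{theorem}[Return to equilibrium]\label{thm:main}
Assume \eqref{eq:standing}. Then every event in $\bigcap_{t}\FF_t$ has $\mu$-measure zero or one, so that $(X,\mu,\Phi_t)$ is a Kolmogorov flow. In particular, for every probability measure $\nu\ll\mu$ and every bounded measurable function $O$ on $X$,
\begin{equation}\label{eq:mixing}
\lim_{t\to\infty}\int_X O\circ\Phi_t\,\ud\nu=\int_X O\,\ud\mu .
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
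\item The charge density need not be radial, and the total charge may vanish. The potential need not be convex or bounded below. Both conditions in \eqref{eq:standing} are necessary: the second for $\mu$ to exist, and the first to prevent conservation of the energy of the particle.
\item The proof gives no rate of convergence. It relies on \eqref{eq:monotone} and on Huygens' principle, so it does not cover the kinetic energy $|p|^2/2$ or a massive field.
\end{enumerate}
\end{remark}

\section{Applications and examples}\label{sec:apps}

\subsection{Convergence of local states}

The Kolmogorov property gives more than \eqref{eq:mixing} for observables in a bounded region.

\begin{corollary}[Total variation]
Let $\nu\ll\mu$ be a probability measure and let $L>0$. Let $Y_t$ consist of $q(t)$, $p(t)$, and the restrictions of $\varphi(t)$ and $\varpi(t)$ to $\{|x|<L\}$. As $t\to\infty$, the law of $Y_t$ under $\nu$ converges in total variation to the law of $Y_0$ under $\mu$.
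\end{corollary}

\begin{proof}
Let $l>L$ and $D:=\{|q(t-l)|<l-L\}$. If $f$ is supported in $\{|x|<L\}$, then $e_f(t)$ is supported in $\{|\tau-t|\leqslant L\}$. By \eqref{eq:fields} and the proof of Lemma \ref{lem:filtrations}, $Y_t$ agrees on $D$ with an $\FF_{t-l}$-measurable variable. The distance between the two laws is therefore at most
\begin{equation*}
\big\|\E_\mu[\ud\nu/\ud\mu\,|\,\FF_{t-l}]-1\big\|_{L^1(\mu)}+\mu(D^c)+\nu(D^c).
\end{equation*}
For large $l$, the last two terms are small uniformly in $t$. For fixed $l$, the first term tends to zero by Theorem \ref{thm:main} and reverse martingale convergence.
\end{proof}

In particular, the law of $(q(t),p(t))$ converges in total variation to the Boltzmann distribution, however weak the coupling and however deep the wells of $V$.

\subsection{Charge densities that violate the Wiener condition}

\begin{example}
Let $\rho\not\equiv0$ be radial, with $\hat\rho=0$ on a sphere of radius $\eta>0$. Take $V(q)=\kappa|q|^2/2$ with $\kappa>0$. Theorem \ref{thm:main} applies to this system. Its linearization at the rest state is
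\begin{equation*}
\dot q=p,\qquad \dot p=-\kappa q+\langle y,g(t,0)\rangle,\qquad \dot y=-p\cdot g(t,0).
\end{equation*}
Here $C(s)$ is an even scalar function whose Fourier transform vanishes at $\eta$. So $\Gamma(i\eta)$ is purely imaginary, and $\kappa:=\eta^2-i\eta\Gamma(i\eta)$ is real. It is positive if $\rho$ is multiplied by a small enough constant. For a vector $\lambda_0\neq0$, set
\begin{equation*}
k_0:=-\int_{-\infty}^0e^{i\eta t}\lambda_0\cdot g(t,0)\,\ud t,\qquad
\alpha_0:=-(i\eta+\Gamma(i\eta))\lambda_0 .
\end{equation*}
The function $k_0$ is smooth and vanishes for $|\tau|\geqslant R$. Differentiation shows that
\begin{equation*}
e^{i\eta t}\big(\alpha_0\cdot q(t)+\lambda_0\cdot p(t)+\langle\theta_ty(t),k_0\rangle\big)
\end{equation*}
is constant along solutions of the linear system. Its modulus is a non-constant conserved quantity, so the linear system is not ergodic for its Gibbs measure. Return to equilibrium in \eqref{eq:model} is in this case a purely nonlinear effect.
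\end{example}

\section{Proof of the main result}\label{sec:proofs}

\subsection{Steering the force}

We begin by showing that the future noise can imitate any external wave that has not yet arrived. The argument is that of \cite[Lemma 4.1]{PSY} and \cite[Lemma 2.1]{Cherny}. Our kernel is diagonal in $\omega$, so the determinant condition of \cite{PSY} is replaced by the non-vanishing of $r(\cdot,\omega)$ for almost every $\omega$.

\begin{lemma}\label{lem:dense}
Let $a\in\R$. Let $A=A(\sigma,\omega)$ be a measurable function on $\Sigma$ that vanishes for $\sigma\leqslant a+R$ and is smooth in $\sigma$, with each derivative bounded on bounded sets. Put
\begin{equation*}
\psi^A(t,x):=\int_{\Sp}A(t-\omega\cdot x,\omega)\,\ud\omega .
\end{equation*}
Then there are $h_n\in\HH_{(a,\infty)}$ such that $\nabla\psi_{h_n}\to\nabla\psi^A$ and $\nabla^2\psi_{h_n}\to\nabla^2\psi^A$, locally uniformly in $(t,x)$.
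\end{lemma}

\begin{proof}
Fix $l>a+R$. The function $A$ and all $r*h$ with $h\in\HH_{(a,\infty)}$ vanish for $\sigma\leqslant a-R$. By integration in $\sigma$ and the Cauchy--Schwarz inequality, it is enough to show that $A'''$ lies in the closure of $\{r'''*h:h\in\HH_{(a,\infty)}\}$ in $\HH_{(a-R,l)}$.

Let $w\in\HH_{(a-R,l)}$ be orthogonal to this set. By Fubini's theorem, for almost every $\omega$,
\begin{equation*}
\int_\R w(\sigma,\omega)\,r'''(\sigma-\tau,\omega)\,\ud\sigma=0\qquad\text{for almost every }\tau>a .
\end{equation*}
Define $\tilde w(s):=w(l-s,\omega)$ and $\tilde r(s):=r'''(s-R,\omega)$ for $s\geqslant0$. Then $\tilde w*\tilde r=0$ on $[0,l-a+R]$.

The real-analytic function $\hat\rho$ is non-zero almost everywhere. Hence, for almost every $\omega$, the function $\tilde r$ does not vanish identically on $[0,2R]$. Theorem \ref{thm:titchmarsh} now gives $\tilde w=0$ almost everywhere on $[0,l-a-R]$. Thus $w=0$ for $\sigma>a+R$, and $w$ is orthogonal to $A'''$.
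\end{proof}

\subsection{A trap in which every oscillation radiates}

Along a solution of \eqref{eq:system}, write $g=g(t,q(t))$ and introduce the symmetric matrices
\begin{equation*}
D:=\nabla_pv(p),\qquad G:=\nabla_xg(t,q),\qquad M:=-\nabla^2V(q)+\langle y,G\rangle .
\end{equation*}
The entries of $G$ belong to $\HH$. The linearized system in $\R^6\times\HH$ reads
\begin{equation}\label{eq:linear}
\dot{\delta q}=D\,\delta p,\qquad
\dot{\delta p}=M\,\delta q+\langle\delta y,g\rangle,\qquad
\dot{\delta y}=-(D\,\delta p)\cdot g-v\cdot G\,\delta q .
\end{equation}
Its adjoint is
\begin{equation}\label{eq:adjoint}
\dot\alpha=-M\lambda+\langle k,G\rangle v,\qquad
\dot\lambda=D(\langle k,g\rangle-\alpha),\qquad
\dot k=-\lambda\cdot g,
\end{equation}
in the sense that $\alpha\cdot\delta q+\lambda\cdot\delta p+\langle k,\delta y\rangle$ is constant in time. If $q=p=0$ and $M=-\kappa I$, then \eqref{eq:adjoint} becomes
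\begin{equation}\label{eq:rest}
\dot\alpha=\kappa\lambda,\qquad
\dot\lambda=\langle k,g(t,0)\rangle-\alpha,\qquad
\dot k=-\lambda\cdot g(t,0).
\end{equation}

\begin{lemma}\label{lem:rest}
For all but countably many $\kappa\in\R$, the following holds. If $(\alpha,\lambda,k)$ solves \eqref{eq:rest} on $[0,\infty)$ and $k(t)$ is supported in $\WW(t,0)$ for every $t\geqslant0$, then $(\alpha,\lambda,k)=0$.
\end{lemma}

\begin{proof}
Let $\mathscr{N}$ be the space of initial values of such solutions, with complex values allowed. It is closed. Since $k(2R)$ vanishes on $\WW(0,0)$, each such solution satisfies
\begin{equation*}
k(0)=\one_{\WW(0,0)}\int_0^{2R}\lambda(t)\cdot g(t,0)\,\ud t .
\end{equation*}
For initial values in the unit ball, the functions $\lambda$ are bounded and equicontinuous on $[0,2R]$. The unit ball of $\mathscr{N}$ is therefore compact, and $\mathscr{N}$ has finite dimension.

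The maps $(\alpha,\lambda,k)(0)\mapsto(\alpha(t),\lambda(t),\theta_tk(t))$ form a continuous semigroup on $\mathscr{N}$. If $\mathscr{N}\neq\{0\}$, its generator has an eigenvector. This gives a non-zero solution with $\alpha=\alpha_0e^{\zeta t}$ and $\lambda=\lambda_0e^{\zeta t}$ for some $\zeta\in\mathbb{C}$. We have $\lambda_0\neq0$. Otherwise $k$ would be constant in time, hence zero by the support condition, and $\alpha$ would vanish too.

On $\{\tau>R\}$, both $k(0)$ and $g(t',0)$ with $t'\leqslant0$ vanish. So in this region
\begin{equation}\label{eq:k}
k(t)=-\int_{-\infty}^te^{\zeta t'}\lambda_0\cdot g(t',0)\,\ud t' .
\end{equation}
For $t>2R$, this yields $\langle k(t),g(t,0)\rangle=-e^{\zeta t}\Gamma(\zeta)\lambda_0$. The first two equations in \eqref{eq:rest} then give
\begin{equation}\label{eq:char}
\big(\zeta^2+\zeta\Gamma(\zeta)+\kappa\big)\lambda_0=0 .
\end{equation}
The left side of \eqref{eq:k} vanishes for $R<\tau<t-R$. Therefore
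\begin{equation*}
(\omega\cdot\lambda_0)\int_\R e^{\zeta s}r'(s,\omega)\,\ud s=0\qquad\text{for all }\omega\in\Sp .
\end{equation*}
The first factor is non-zero for almost every $\omega$, so the integral vanishes for all $\omega$ by continuity. Choose $\omega$ with $r'(\cdot,\omega)\not\equiv0$. Then $\zeta$ is a zero of a non-trivial entire function that does not depend on $\kappa$. There are countably many such $\zeta$, and \eqref{eq:char} allows at most three values of $\kappa$ for each of them.
\end{proof}

We fix one admissible $\kappa$ for the rest of this section.

\subsection{Non-degenerate trajectories}

The next result says that, from \emph{every} initial state, a suitable incoming wave produces a trajectory with controllable linearization.

\begin{prop}\label{prop:regular}
Let $a>0$ and $(q_0,p_0,u_-)\in\R^6\times\EE_{(-\infty,a)}$. There exist $h\in\HH_{(a,\infty)}$ and $T>0$, with $b:=T-R-3>a$, such that the solution of \eqref{eq:system} with initial value $(q_0,p_0,u_-+h)$ has the following properties.
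\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item $|q(T)|\leqslant1$.
\item The operator $\Lambda:\HH_{(a,\infty)}\to\R^6\times\HH_{(b,\infty)}$ has dense range, where
\begin{equation*}
\Lambda\,\delta y(0):=\big(\delta q(T),\delta p(T),\one_{\{\tau>b\}}\delta y(T)\big)
\end{equation*}
is defined by \eqref{eq:linear} with $\delta q(0)=\delta p(0)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: an ideal external wave.} Let $t_0:=a+R+1$. Choose a smooth path $\bar q:[0,\infty)\to\R^3$ with speed less than one, which agrees on $[0,t_0]$ with the trajectory starting from $(q_0,p_0,u_-)$, and which vanishes for $t\geqslant t_0'$, for some $t_0'>t_0$. Let $\bar p$ be the corresponding momentum, and set
\begin{equation*}
\bar y(t):=u_--\int_0^t\dot{\bar q}(s)\cdot g(s,\bar q(s))\,\ud s,\qquad
F:=\dot{\bar p}+\nabla V(\bar q)-\langle\bar y,g(t,\bar q)\rangle .
\end{equation*}
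The missing force $F$ is smooth and vanishes on $[0,t_0]$.

Let $\Omega\subset\Sp$ be a hemisphere on which $\omega\cdot\bar q(t_0)\leqslant0$. By \eqref{eq:monotone}, we can define $A_1$ by
\begin{equation*}
A_1'(t-\omega\cdot\bar q(t),\omega):=\frac{3}{2\pi}\one_\Omega(\omega)\,\omega\cdot F(t),\qquad t\geqslant t_0,
\end{equation*}
and $A_1(\sigma,\omega):=0$ for $\sigma\leqslant t_0-\omega\cdot\bar q(t_0)$. Then $A_1$ vanishes for $\sigma\leqslant t_0$. Since $\int_\Omega\omega\omega^\top\ud\omega=\frac{2\pi}{3}I$, we have $-\nabla\psi^{A_1}(t,\bar q(t))=F(t)$ for all $t\geqslant0$.

Next let $A_2(\sigma,\omega):=\omega\cdot S(\sigma)\omega$, where $S$ is a smooth function with values in the symmetric matrices that vanishes for $\sigma\leqslant t_0'$. This wave exerts no force along $\bar q$. Indeed, for $t\leqslant t_0'$ it has not arrived, by \eqref{eq:monotone}, and for $t\geqslant t_0'$ the force is the integral of an odd function of $\omega$. Its Hessian at the origin is
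\begin{equation*}
\nabla^2\psi^{A_2}(t,0)=\frac{4\pi}{15}\big(2S''(t)+(\operatorname{tr}S''(t))I\big).
\end{equation*}
The map $S''\mapsto2S''+(\operatorname{tr}S'')I$ is a bijection of the symmetric matrices. With $A:=A_1+A_2$ and $t_1:=t_0'+1$, we can therefore choose $S$ so that
\begin{equation}\label{eq:trap}
-\nabla^2V(0)+\langle\bar y(t),\nabla_xg(t,0)\rangle-\nabla^2\psi^A(t,0)=-\kappa I,\qquad t\geqslant t_1 .
\end{equation}
By construction, $(\bar q,\bar p,\bar y)$ solves \eqref{eq:system} with the additional force $-\nabla\psi^A(t,q)$.

\emph{Step 2: approximation by incoming waves.} If $(q,p,y)$ solves \eqref{eq:system} with initial value $(q_0,p_0,u_-+h)$, then $(q,p,y-h)$ solves the same system with initial value $(q_0,p_0,u_-)$ and the additional force $-\nabla\psi_h(t,q)$. We apply Lemma \ref{lem:dense} to $A$ and use Gronwall's inequality and \eqref{eq:trap}. For every integer $j\geqslant1$, we obtain $h_j\in\HH_{(a,\infty)}$ whose solution satisfies
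\begin{equation}\label{eq:close}
|q_j(t)|+|p_j(t)|+|M_j(t)+\kappa I|\leqslant 1/j,\qquad t_1\leqslant t\leqslant T_j:=t_1+j .
\end{equation}
For large $j$ we have $b_j:=T_j-R-3>a$, and (i) holds. It remains to show that (ii) holds for some such $j$.

\emph{Step 3: duality.} Suppose that (ii) fails for all large $j$. Take a non-zero vector in $\R^6\times\HH_{(b_j,\infty)}$ orthogonal to the range, and let $(\alpha_j,\lambda_j,k_j)$ solve \eqref{eq:adjoint} with this value at time $T_j$. Orthogonality means that $k_j(0)=0$ on $\{\tau>a\}$.

Put $k_j^+:=\one_{\{\tau>a\}}k_j$. For $t\in[t_1,T_j]$, the window $\WW(t,q_j(t))$ lies in $\{\tau>a\}$. Hence $(\alpha_j,\lambda_j,k_j^+)$ also solves \eqref{eq:adjoint} on this interval. It is non-zero at $T_j$, so we may normalize it to have norm one at $t_1$.

Integrating the equation for $k_j$ from both ends gives
\begin{equation*}
k_j^+(t)=-\one_{\{\tau>a\}}\int_0^t\lambda_j\cdot g\,\ud s
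=k_j(T_j)+\int_t^{T_j}\lambda_j\cdot g\,\ud s,\qquad t\in[t_1,T_j].
\end{equation*}
By \eqref{eq:monotone}, the first expression vanishes for $\tau>t-\omega\cdot q_j(t)+R$. The second vanishes for $\tau<\min\{b_j,\,t-\omega\cdot q_j(t)-R\}$. Consequently,
\begin{equation}\label{eq:support}
k_j^+(t)\text{ is supported in }\WW(t,q_j(t)),\qquad t_1\leqslant t\leqslant T_j-4 .
\end{equation}

By \eqref{eq:close}, the coefficients of \eqref{eq:adjoint} converge to those of \eqref{eq:rest}, locally uniformly on $[t_1,\infty)$. The normalized solutions are thus locally bounded and equicontinuous. Along a subsequence, $(\alpha_j,\lambda_j)$ converges locally uniformly. The windows at times $t_1$ and $t_1+2R+3$ are disjoint, so \eqref{eq:support} implies
\begin{equation*}
k_j^+(t_1)=\one_{\WW(t_1,q_j(t_1))}\int_{t_1}^{t_1+2R+3}\lambda_j(s)\cdot g(s,q_j(s))\,\ud s
\end{equation*}
for large $j$. Hence $k_j^+(t_1)$ converges in the norm of $\HH$. The limit is a solution of \eqref{eq:rest} on $[t_1,\infty)$, with norm one at $t_1$ and with $k(t)$ supported in $\WW(t,0)$. After a translation of $t$ and $\tau$, this contradicts Lemma \ref{lem:rest}.
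\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $B\in\bigcap_t\FF_t$, and put $B_n:=\Phi_n(B)$ and $m_n:=\E_\mu[\one_{B_n}\,|\,\GG_0]$. Then $\mu(B_n)=\mu(B)$, and $B_n\in\FF_t$ for every $t$. By Lemma \ref{lem:filtrations} and martingale convergence,
\begin{equation}\label{eq:martingale}
\|\one_{B_n}-m_n\|_{L^1(\mu)}=\big\|\one_B-\E_\mu[\one_B\,|\,\GG_n]\big\|_{L^1(\mu)}\to0 .
\end{equation}

Fix $L>0$ and let $a:=L+R+1$. Realize the white noise as $u=u_-+u_+$, with independent parts in $\EE_{(-\infty,a)}$ and $\EE_{(a,\infty)}$. On $\{|q_0|<L\}$, Definition \ref{def:filtrations} shows that $m_n$ is a function of
\begin{equation*}
z:=(q_0,p_0,u_-)\in \mathscr{Y}:=\{|q_0|<L\}\times\R^3\times\EE_{(-\infty,a)} .
\end{equation*}
We equip $\mathscr{Y}$ with the restriction of the law of $z$, which charges every non-empty open set. Call an open set $N\subset\mathscr{Y}$ \emph{good} if $m_n(z)-m_n(z')\to0$ in measure on $N\times N$. We first show that every $z_*\in\mathscr{Y}$ has a good neighbourhood.

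\emph{Step 1: local coordinates.} Take $h$, $T$, and $b$ from Proposition \ref{prop:regular}, applied to $z_*$. Split $u_+=u_1+u_2$ further, with independent parts in $\EE_{(a,b)}$ and $\EE_{(b,\infty)}$. The map
\begin{equation*}
\Theta(z,u_1,u_2):=\big(q(T),\,p(T),\,u_2+\one_{\{\tau>b\}}(y(T)-y(0))\big)\in\R^6\times\EE_{(b,\infty)}
\end{equation*}
is smooth. Let $x_*$ be the point with $z=z_*$, $u_1=\one_{\{\tau<b\}}h$, and $u_2=\one_{\{\tau>b\}}h$. The derivative of $\Theta$ at $x_*$, restricted to $\HH_{(a,b)}\times\HH_{(b,\infty)}$, is $\Lambda$.

By Lemma \ref{lem:flow}(i) and the compactness of $\HH\subset\EE$, the operator $\Lambda$ differs from $(h_1,h_2)\mapsto(0,h_2)$ by a compact operator. So $\Lambda\HH_{(b,\infty)}$ is closed and has finite codimension. As $\Lambda$ has dense range, there is a finite-dimensional space $\mathbb{L}\subset C_c^\infty((a,b)\times\Sp)$ such that $\Lambda$ maps $\mathbb{L}\times\HH_{(b,\infty)}$ onto $\R^6\times\HH_{(b,\infty)}$. This restriction is Fredholm of index $d:=\dim\mathbb{L}-6$, so its kernel has dimension $d$. Choose a continuous linear map $\ell:\mathbb{L}\times\EE_{(b,\infty)}\to\R^d$ that is injective on the kernel.

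The orthogonal projection of $\HH_{(a,b)}$ onto $\mathbb{L}$ extends continuously to $\EE_{(a,b)}$. It splits $u_1=\xi+u_1^\perp$ into independent parts, with $\xi\in\mathbb{L}$. Identify $\mathbb{L}$ with $\R^d\times\R^6$, and define
\begin{equation*}
\Xi(z,u_1^\perp,\xi,u_2):=\big(z,\,u_1^\perp,\,\ell(\xi,u_2),\,\Theta(z,\xi+u_1^\perp,u_2)\big).
\end{equation*}
This is a self-map of a Hilbert space. We give that space the product of the Gaussian laws of $u_-$, $u_1^\perp$, $\xi$, and $u_2$, and of a standard Gaussian measure in $(q_0,p_0)$. This reference measure is equivalent to the law of $(z,u_1^\perp,\xi,u_2)$.

The map $\Xi-\mathrm{id}$ is smooth with values in the Cameron--Martin space, so $\Xi'(x_*)$ is a compact perturbation of the identity. It is also injective. Indeed, a vector in its kernel has $\delta z=0$ and $\delta u_1^\perp=0$, and its last equation forces $\delta u_2\in\HH_{(b,\infty)}$. Then $(\delta\xi,\delta u_2)$ is annihilated by both $\Lambda$ and $\ell$, and so it vanishes.

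Hence $\Xi'(x_*)$ is invertible. By the inverse function theorem, $\Xi$ maps a neighbourhood $U$ of $x_*$ diffeomorphically onto a product $N\times N'\times N''$ of open sets. The three factors correspond to $z$, to $(u_1^\perp,\ell)$, and to $\Theta$. We may assume that $N\subset\mathscr{Y}$ and that $|q(T)|<2$ on $U$. By Theorem \ref{thm:ramer}, both $\Xi|_U$ and its inverse preserve null sets.

\emph{Step 2: the set $N$ is good.} On $U$ we have $T-\omega\cdot q(T)-R-1>b$ for all $\omega$. The variables that generate $\FF_T$ are therefore Borel functions of $\Theta$ on $U$. As $B_n\in\FF_T$, there are Borel functions $f_n$ with $\one_{B_n}=f_n\circ\Theta$ on $U$.

Convergence in measure is unaffected by passing to an equivalent finite measure. So \eqref{eq:martingale} implies that $f_n(\vartheta)-m_n(z)\to0$ in the product measure on the set of $(z,\vartheta)\in N\times N''$. Applying this to $(z,\vartheta)$ and to $(z',\vartheta)$, we see that $N$ is good.

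\emph{Step 3: conclusion.} If two good sets intersect, then their intersection has positive measure. Comparison with a third point in the intersection shows that their union is good. The space $\mathscr{Y}$ is connected and has a countable cover by good sets, any two of which are joined by a finite chain of intersecting ones. Thus $\mathscr{Y}$ itself is good.

By \eqref{eq:martingale}, $\one_{B_n}(x)-\one_{B_n}(x')\to0$ in $\mu\otimes\mu$-measure on $\{|q_0|<L,\ |q_0'|<L\}$. Since $L$ is arbitrary,
\begin{equation*}
2\mu(B)\big(1-\mu(B)\big)=(\mu\otimes\mu)\big\{\one_{B_n}(x)\neq\one_{B_n}(x')\big\}\to0 .
\end{equation*}
Hence $\mu(B)\in\{0,1\}$. Together with Lemma \ref{lem:filtrations}, this is the Kolmogorov property.

Finally, let $O$ be bounded and $\FF_{-l}$-measurable. Then $O\circ\Phi_t$ is $\FF_{t-l}$-measurable, and \eqref{eq:mixing} follows because $\E_\mu[\ud\nu/\ud\mu\,|\,\FF_{t-l}]\to1$ in $L^1(\mu)$. A general bounded $O$ is the limit in $L^1(\mu)$ of the uniformly bounded functions $\E_\mu[O\,|\,\FF_{-l}]$. The error of this approximation in \eqref{eq:mixing} is small uniformly in $t$, since $\mu$ is invariant and $\nu\ll\mu$. \qed

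\appendix

\section{The theorems of Titchmarsh and Ramer}\label{app:tools}

\begin{theorem}[Titchmarsh \cite{Titchmarsh}]\label{thm:titchmarsh}
Let $f_1$ and $f_2$ be locally integrable on $[0,\infty)$, and assume that $\int_0^sf_1(s-s')f_2(s')\,\ud s'=0$ for almost every $s\in[0,l]$. Then there are $l_1,l_2\geqslant0$ with $l_1+l_2\geqslant l$ such that $f_i=0$ almost everywhere on $[0,l_i]$, for $i=1,2$.
\end{theorem}

\begin{theorem}[Ramer \cite{Ramer}]\label{thm:ramer}
Consider a centred Gaussian measure with full support on a separable Hilbert space, and let $\mathfrak{H}$ be its Cameron--Martin space. Let $U$ be open, and let $K:U\to\mathfrak{H}$ be continuously Fr\'echet differentiable. If $\mathrm{id}+K$ is a diffeomorphism of $U$ onto an open set, then this map and its inverse send null sets to null sets.
\end{theorem}

This is a special case of Ramer's change of variables theorem. That theorem requires $K'(x)|_{\mathfrak{H}}$ to be Hilbert--Schmidt and continuous in $x$ in that norm, and $\mathrm{id}+K'(x)$ to be invertible on $\mathfrak{H}$. The first requirement holds because the embedding of $\mathfrak{H}$ is Hilbert--Schmidt. The second holds because $K'(x)$ takes values in $\mathfrak{H}$.

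\section{Proof of Lemma \ref{lem:flow}}\label{app:flow}

(i) The function $g$ is smooth in $(t,x)$ with values in $C_c^\infty(\Sigma)^3$. So \eqref{eq:system} is an ordinary differential equation with a smooth vector field for $(q,p,y-u)\in\R^6\times\HH$, depending smoothly on the parameter $u\in\EE$. On a bounded time interval, $q$ is bounded because $|v|<1$. Then $y-u$ is bounded in $\HH$, and $p$ is bounded as well. Solutions are therefore global. The flow property follows from $\theta_tg(t+t',x)=g(t',x)$.

To prove invariance, take an orthonormal basis of $\HH$ consisting of test functions, and let $\Pi_n$ be the projection onto its first $n$ elements. Replace $g$ by $\Pi_ng$ in \eqref{eq:system}. Then $y-\Pi_ny$ is constant, and $(q,p,\Pi_ny)$ follows a divergence-free vector field that conserves
\begin{equation*}
\sqrt{1+|p|^2}+V(q)+\tfrac12\|\Pi_ny\|^2_{\HH} .
\end{equation*}
By Liouville's theorem, this truncated evolution preserves $\mu$. Its equation for $p$ is
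\begin{equation*}
\dot p=-\nabla V(q)+\langle\Pi_nu,g(t,q)\rangle-\int_0^t\big\langle v(s)\cdot\Pi_ng(s,q(s)),\,g(t,q(t))\big\rangle\,\ud s .
\end{equation*}
Now $\Pi_nu\to u$ in $\EE$ for $\gamma$-almost every $u$, and $\Pi_ng\to g$ in $\HH^3$ locally uniformly. By Gronwall's inequality, the truncated solutions converge in $X$ almost surely. So $(q(t),p(t),y(t))$ has law $\mu$. Since $\theta_t$ preserves $\gamma$, the map $\Phi_t$ preserves $\mu$.

(ii) The Fourier transform of $f^\sharp(\cdot,\omega)$ at $s$ is $\hat f(s\omega)/(\sqrt8\,\pi)$, and $f^\sharp$ is even under $(s,\omega)\mapsto(-s,-\omega)$. Plancherel's theorem and parity give
\begin{equation}\label{eq:radon}
\begin{aligned}
\langle e_{f_1},e_{f_2}\rangle&=\langle f_1,(-\Delta)^{-1}f_2\rangle, &\qquad \langle e_{f_1},\dot e_{f_2}\rangle&=0,\\
\langle\dot e_{f_1},\dot e_{f_2}\rangle&=\langle f_1,f_2\rangle, & \ddot e_f&=e_{\Delta f}.
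\end{aligned}
\end{equation}
The claims about the law of the fields follow at once.

Write $\rho_x:=\rho(\cdot-x)$, so that $g(t,x)=-\nabla_xe_{\rho_x}(t)$, and set $\tilde y(t):=y(t)-e_{\rho_{q(t)}}(t)$. By \eqref{eq:fields} and \eqref{eq:radon}, we have $\langle\varphi,f\rangle=\langle\tilde y,e_f\rangle$ and $\langle\varpi,f\rangle=\langle\tilde y,\dot e_f\rangle$. By \eqref{eq:system}, the time derivative of $\tilde y$ is $-\dot e_{\rho_x}(t)$ evaluated at $x=q(t)$. Using \eqref{eq:radon} again, we obtain
\begin{equation*}
\frac{\ud}{\ud t}\langle\varphi,f\rangle=\langle\varpi,f\rangle,\qquad
\frac{\ud}{\ud t}\langle\varpi,f\rangle=\langle\varphi,\Delta f\rangle-\langle\rho_q,f\rangle .
\end{equation*}
The force of the field in \eqref{eq:model} is $-\nabla_x\langle\varphi,\rho_x\rangle|_{x=q}=\langle\tilde y,g(t,q)\rangle$. This equals $\langle y,g(t,q)\rangle$, because $\|e_{\rho_x}\|_{\HH}$ does not depend on $x$. \qed

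\end{document}
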